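# Analyticity at real and complex hyperbolic infinity, and for nonlinear Keldysh systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zuily proved that radiation patterns on analytic asymptotically hyperbolic manifolds are analytic, and that smooth solutions of Vasy's operator are analytic. We prove a necessary and sufficient criterion for this kind of analyticity. It covers fully nonlinear systems, and tangential operators that are only subelliptic on a contact manifold. We deduce Zuily's theorem for asymptotically complex hyperbolic manifolds, locally, without evenness, and with the exact exceptional set. We extend the Galkowski–Zworski theorem on Keldysh operators to complex symbols and to nonlinear systems. The method also proves local convergence of the Lee–Melrose expansion of the Cheng–Yau metric, which was expected to fail.

## 1. Introduction

Write $\mathbb N_0=\{0,1,2,\dots\}$ and $\mathbb N=\mathbb N_0\setminus\{0\}$. A function is *analytic at a boundary point* if it is the restriction of an analytic function defined near that point.

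### 1.1. Known results

Zuily [Zu] proved that radiation patterns of resonant states on analytic asymptotically hyperbolic (AH) manifolds are analytic for $\lambda\notin-\frac i2\mathbb N$. He also proved that smooth solutions of Vasy's operator are analytic for $\lambda\notin-i\mathbb N$. His proofs rest on the linear scalar theory of Bolley–Camus–Hanouzet [BCH] and Baouendi–Goulaouic [BG1].

The strongest later result known to us is due to Galkowski and Zworski [GZ]. They prove analyticity of smooth solutions for every analytic scalar operator
$$P=x\partial_x^2+a(x,y)\partial_x+Q(x,y,\partial_y)\tag{1.1}$$
in which $Q$ is of second order and **elliptic, with real principal symbol**. This removes the exceptional values for even AH metrics. They deduce it from a microlocal theorem at radial points, which we neither use nor reprove.

On the elliptic side, analyticity is known for several particular classes of degenerate nonlinear equations; see [HJ1], [HL], [KRS], [FK].

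On asymptotically complex hyperbolic (ACH) manifolds the tangential operator is not elliptic. Their $C^\infty$ scattering theory is developed in [EMM] and [GS], but we know of no analogue of Zuily's theorem. For the related Cheng–Yau equation, Han and Jiang [HJ2] proved convergence of the boundary expansion when the *whole* boundary is analytic. Locally they obtained Gevrey-2 estimates, and they suggested, on the basis of a model equation, that local convergence fails.

### 1.2. Radiation patterns

Let $\overline M$ be a manifold with boundary, of dimension $d+1\ge2$, with an analytic collar $(t,y)$, $t\ge0$, near a point $o\in\partial M$. We consider two kinds of metrics that are *analytic near $o$*.

* **AH:** $g=t^{-2}(dt^2+\gamma)+tg_1$. Here $\gamma$ is an analytic metric on $\partial M$, and $g_1$ is a quadratic form in $dt/t$, $dy_j/t$ with coefficients analytic at $o$. Put $d_*=d$.
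* **ACH:** $d=2n+1\ge3$ and $g=t^{-2}(dt^2+\gamma)+t^{-4}\theta^2+tg_1$. Here $\theta$ is an analytic contact form. On $\ker\theta$, $\gamma=\frac12d\theta(\cdot,\mathsf J\cdot)$ is a metric, for an analytic almost complex structure $\mathsf J$; it annihilates the Reeb field. The form $g_1$ is quadratic in $dt/t$, $dy_j/t$, $\theta/t^2$, with coefficients analytic at $o$. Put $d_*=2n+2$.

The second class is the analytic version of that in [GS], with the metric divided by $4$. Set
$$\sigma=\frac{d_*}2-i\lambda,\qquad \mathcal E_1=-i\big(\tfrac12+\mathbb N_0\big),\qquad 
\mathcal E_2=\begin{cases}\emptyset&\text{(AH)},\\-i(n+1+2\mathbb N_0)&\text{(ACH)}.\end{cases}$$

**Theorem A.** *Let $g$ be AH or ACH and analytic near $o$, and let $\lambda\notin\mathcal E_1\cup\mathcal E_2$. Suppose that $F$ is smooth up to the boundary near $o$, that $f$ is analytic at $o$, and that*
$$\big(\Delta_g+d_*^2/4+\lambda^2\big)(t^\sigma F)=t^{\sigma+1}f.$$
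*Then $F$ is analytic at $o$. If $g$ and $F$ are invariant under $t\mapsto-t$, it suffices that $\lambda\notin\mathcal E_2$.*

*Each of these statements fails at every $\lambda$ it excludes, already for $f=0$ on real or complex hyperbolic space.*

Suppose $\overline M$ is compact and $g$ is a smooth AH or ACH metric, analytic near $o$. Let $R(\lambda)=(-\Delta_g-d_*^2/4-\lambda^2)^{-1}$. For $h\in C_c^\infty(M)$, the function $t^{-\sigma}R(\lambda)h$ continues meromorphically in $\lambda$ with values in $C^\infty(\overline M)$. The continuation is to $\mathbb C\setminus(-\frac i2\mathbb N)$ in the AH case [MM], [Gu], and to $\mathbb C\setminus(\mathcal E_1\cup\mathcal E_2)$ in the ACH case [EMM], [GS].

**Corollary.** *At every point of these regions, every Laurent coefficient of $R(\lambda)h$ is a finite sum $t^\sigma\sum_j(\log t)^jF_j$ with all $F_j$ analytic at $o$. In particular, resonant states and generalized resonant states have radiation patterns analytic at $o$.*

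For even ACH metrics one could also try to combine [GZ] with Quan's extension of the operator across the boundary (see [Cu]). That route needs evenness and a solution on both sides. Theorem A needs neither.

### 1.3. Keldysh equations

**Theorem B.** *Let $u$ be smooth near $0\in\mathbb R_x\times\mathbb R^d_y$. It is analytic near $0$ in each of the following cases.*

**(a)** *$Pu$ is analytic, where $P$ is given by (1.1) with complex analytic coefficients, and the quadratic form $Q_0$ defining the principal part of $Q$ at the origin has the following property: $Q_0(\mathbb R^d\setminus0)$ is disjoint from at least one of $(-\infty,0]$ and $[0,\infty)$.*

**(b)** *$u$ is $\mathbb R^\nu$-valued and solves a real-analytic system of $\nu$ equations*
$$\mathcal F\big(x,y,u,\nabla u,\;xu_{xx},\;x\nabla_yu_x,\;\nabla_y^2u\big)=0.$$
*The derivative of $\mathcal F$ in each second-order argument is a scalar multiple of the identity, which is no restriction if $\nu=1$. At the origin, the scalar belonging to $xu_{xx}$ is nonzero, and those belonging to the $u_{y_iy_j}$ form a definite quadratic form.*

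If $d\ne2$, the hypothesis in (a) holds for **every** complex elliptic $Q$. This is clear for $d=1$. For $d\ge3$, two real quadratic forms without a common nontrivial zero have a definite linear combination (Finsler–Calabi), so the range of $Q_0$ lies in an open half-plane. Part (b) applies, for example, to smooth self-similar wave maps into analytic targets across the light cone, with no symmetry assumption.

### 1.4. The Cheng–Yau metric

Let $\Omega\subset\mathbb C^{n+1}$, $n\ge1$, be a smooth bounded strictly pseudoconvex domain. Let $\varrho$ be a smooth defining function, positive in $\Omega$, with $-\varrho$ strictly plurisubharmonic on $\overline\Omega$. Let $w$ be the Cheng–Yau solution [CY] of
$$\det(w_{j\bar k})=e^{(n+2)w},\qquad w|_{\partial\Omega}=\infty.$$

**Theorem C.** *If $\varrho$ is analytic near $o\in\partial\Omega$, then near $o$ the function $w+\log\varrho$ is a convergent power series in the real coordinates centred at $o$ and in $\varrho^{n+2}\log\varrho$.*

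The contact condition is essential here. Models with the same degeneracy rates but commuting tangential fields do have non-analytic solutions, as $\partial_t^2+\partial_p^2+t^2\partial_z^2$ does [BG2].

### 1.5. The general criterion

On the half-space $\{(t,y):t\ge0,\ y\in\mathbb R^d\}$ we use one of two systems of vector fields $Z=(Z_0,\dots,Z_d)$.

* **Flat case:** $m=d$, $X_j=\partial_{y_j}$, and $Z=(\partial_t,X_1,\dots,X_m)$.
* **Contact case:** $m=2n$, $d=2n+1$, $y=(p,q,z)\in\mathbb R^n\times\mathbb R^n\times\mathbb R$, and
$$X_j=\partial_{p_j},\quad X_{n+j}=\partial_{q_j}+p_j\partial_z,\quad T=\partial_z=[X_1,X_{n+1}],\quad Z=(\partial_t,X_1,\dots,X_m,tT).$$

Fix one of two meanings of the word *admissible*:

* *Neumann:* $\partial_tu=0$ at $t=0$;
* *even:* all odd $t$-derivatives of $u$ vanish at $t=0$.

For functions with only $l$ derivatives, we impose the conditions of order less than $l$.

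Put $B=t^{-1}\partial_t$ and $\mathcal Ju=(u,(Z_iu),(Z_iZ_ju),Bu)$. We consider smooth admissible $\mathbb C^\nu$-valued solutions, near the origin, of
$$\mathcal F(t,y,\mathcal Ju)=0,\tag{1.2}$$
where $\mathcal F$ is $\mathbb C^\nu$-valued and holomorphic near $(0,0,\mathcal Ju(0))$. The *model* at $u$ is
$$N=\sum_{i,j=0}^dA_{ij}Z_iZ_j+\Gamma B.$$
The matrices $A_{ij}$ and $\Gamma$ are the derivatives of $\mathcal F$ at that point in the arguments $Z_iZ_ju$ and $Bu$. We call $N$ *elliptic* if $\sum A_{ij}\zeta_i\zeta_j$ is invertible for all $\zeta\in\mathbb R^{d+1}\setminus0$.

Define reduced operators by keeping $B$ and substituting for $Z$.

* For $\eta\in\mathbb R^m$, substitute $X_j\to i\eta_j$ and $tT\to0$. This gives $N_\eta$ on $\mathbb R_+$.
* In the contact case, substitute $Z\to(\partial_t,\partial_p,\pm ip,\pm it)$. This gives $N_\pm$ on $\mathbb R_+\times\mathbb R^n_p$.

**Theorem D.** *For an elliptic model $N$, the following are equivalent.*

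1. *No $N_\eta$ with $\eta\ne0$ annihilates a nonzero admissible element of $H^\infty(\mathbb R_+)$. In the contact case, moreover, neither of $N_\pm$ annihilates a nonzero admissible Schwartz function.*
2. *Every smooth admissible solution of every system (1.2) with model $N$ is analytic at the origin.*
3. *Every smooth admissible solution of $Nu=0$ near the origin is analytic there.*

The linear scalar flat case essentially belongs to the theory of [BCH]. A condition on the model is needed even there, although the version quoted in [Zu] omits it: consider $t\Delta$. The new content is the contact case, the criterion for general nonlinear systems, and the resulting extensions in Theorems A–C.

**Method and credit.** We use the parameter trick of Masuda and Angenent [An], localized by flows as in Koch–Rüland–Shi [KRS]. Our main observation is that *polynomial contact Hamiltonians vanishing on a sphere* give localized flows which preserve the subelliptic structure and depend analytically on the parameter. This replaces the delicate localizations that Treves [Tr] and Tartakoff [Ta] needed in the interior linear theory. Condition 1 is of Grushin–Rockland type, the use of Hardy's inequality follows [BCH], and Section 4 is a Fuchsian argument in the spirit of [KL] and [HJ1].

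## 2. An a priori estimate

In Sections 2 and 3, $N$ is elliptic and satisfies condition 1. We write $Z^I$ for a product of $|I|$ of the fields $Z_i$, and $\|\cdot\|$ for the $L^2$ norm.

If $\phi\in H^{l+2}(\mathbb R_+)$ and $\phi'(0)=0$, then $B\phi(t)=\int_0^1\phi''(\vartheta t)\,d\vartheta$. Minkowski's inequality gives Hardy's inequality
$$\|\partial_t^lB\phi\|\le(l+\tfrac12)^{-1}\|\partial_t^{l+2}\phi\|.\tag{2.1}$$

**Proposition 1.** *For all large $k$ there is $C$ such that every compactly supported admissible $v\in C^{k+2}$ on the closed half-space satisfies*
$$\sum_{|I|=k+2}\|Z^Iv\|^2\le C\sum_{|I|=k}\|Z^INv\|^2.$$

*Proof.* We use the following principle twice. Let $E^k$ be a decreasing scale of Hilbert spaces, and let $L$ map the admissible elements of $E^{k+2}$ boundedly to $E^k$. Suppose that for every large $k$,
$$\|\phi\|_{E^{k+2}}\le C\|L\phi\|_{E^k}+(\text{a compact seminorm of }\phi).$$
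Then the kernels are finite-dimensional and decrease with $k$, so they stabilize. If $L$ has no admissible kernel in $\bigcap E^k$, it is therefore injective for all large $k$. The compact term can then be dropped, by the usual contradiction argument.

*Step 1: the operators $N_\eta$.* Let $|\eta|=1$. Ellipticity makes $A_{00}$ invertible. Take $k\ge2\|A_{00}^{-1}\Gamma\|$, differentiate $N_\eta\phi$ exactly $k$ times, and absorb the term containing $B$ by (2.1). This gives
$$\|\phi\|_{H^{k+2}}\le C\big(\|N_\eta\phi\|_{H^k}+\|\phi\|_{H^{k+1}}\big).$$

If $\phi$ is supported in $[R,\infty)$ with $R$ large, the last term can be omitted. Indeed, ellipticity and the Fourier transform give such an estimate for $N_\eta-\Gamma B$, while $\|B\phi\|_{H^k}\le CR^{-1}\|\phi\|_{H^{k+1}}$. For general $\phi$, a cutoff therefore replaces the last term by the compact seminorm $\|\phi\|_{H^{k+1}(0,R+1)}$.

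By the principle, $N_\eta$ is bounded below for some $k=k(\eta)$. This persists for nearby $\eta$, and injectivity for one $k$ implies injectivity for all larger $k$. By compactness of the sphere, for every large $k$ the lower bound holds uniformly in $|\eta|=1$. Rescaling $t$ gives
$$\sum_{j\le k+2}|\eta|^{k+2-j}\|\partial_t^j\phi\|\le C\sum_{j\le k}|\eta|^{k-j}\|\partial_t^jN_\eta\phi\|,\qquad\eta\ne0.\tag{2.2}$$
In the flat case, Plancherel's theorem in $y$ finishes the proof.

*Step 2: the operators $N_\pm$.* Let $S^l$ be the space on $\mathbb R_+\times\mathbb R^n$ with squared norm
$$\sum_{|\alpha|\le l}\|\langle(t,p)\rangle^{l-|\alpha|}\partial^\alpha\phi\|^2.$$
The inclusion $S^{l+1}\subset S^l$ is compact, and $\bigcap S^l$ is the Schwartz space. We claim that admissible $\phi$ satisfy
$$\|\phi\|_{S^{k+2}}\le C\big(\|N_\pm\phi\|_{S^k}+\|\phi\|_{S^{k+1}}\big).\tag{2.3}$$

Choose $\chi\in C_c^\infty(-\frac34,\frac34)$ whose integer translates sum to $1$. Products of its translates give a partition of unity $\chi_a$, indexed by $a=(a_0,a')\in\mathbb N_0\times\mathbb Z^n$. Each $\chi_a$ is independent of $t$ near $t=0$, so it preserves admissibility.

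On $\operatorname{supp}\chi_a$, replace the multipliers $\pm ip,\pm it$ by the constants $\pm ia',\pm ia_0$. If $a_0\ge1$, also discard $\Gamma B$. The errors, and the commutators $[N_\pm,\chi_a]$, are bounded from $S^{k+1}$ to $S^k$ on this support, uniformly in $a$.

For $a_0\ge1$, estimate (2.3) for $\chi_a\phi$ now follows from ellipticity and the Fourier transform in $(t,p)$. For $a_0=0$, it follows from (2.2) with $\eta=(\xi,\pm a')$, where $\xi$ is dual to $p$. Summing squares proves (2.3).

The principle now gives $\|\phi\|_{S^{k+2}}\le C\|N_\pm\phi\|_{S^k}$ for large $k$. Since $\|\psi\|^2\le2\|\partial_{p_1}\psi\|\,\|p_1\psi\|$, the $S^l$ norm is equivalent to the norm formed from products of exactly $l$ of the operators $\partial_t,\partial_p,p,t$.

*Step 3.* Take the Fourier transform of $v$ in $(q,z)$, with dual variables $(\kappa,\tau)$. For $\pm\tau>0$ put
$$t'=|\tau|^{1/2}t,\qquad p'=|\tau|^{1/2}(p+\kappa/\tau).$$
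Then $Z$ becomes $|\tau|^{1/2}(\partial_{t'},\partial_{p'},\pm ip',\pm it')$, and $N$ becomes $|\tau|N_\pm$. Apply Step 2 and integrate in $(\kappa,\tau)$. ∎

## 3. Tangential analyticity

Call $f(t,y)$ *tangentially analytic* if, for all small $t>0$, $f(t,\cdot)$ extends holomorphically to a fixed polydisc about $0$, with a bound independent of $t$.

### 3.1. The flows

Let $O_r=\{t\ge0,\ t^2+|y|^2\le r^2\}$, and fix an integer $K\ge6$.

**Lemma 2.** *There are maps $\Phi_s(t,y)=(t,\varphi(s,t^2,y))$, holomorphic in $(s,t,y)$ near $\{0\}\times O_r\subset\mathbb C^d\times\mathbb C^{1+d}$, with $\Phi_0=\mathrm{id}$ and the following properties.*

1. *For small real $s$, $\Phi_s$ preserves $O_r$. The map $\Phi_s-\mathrm{id}$ vanishes to order at least $K-1$ on the sphere $t^2+|y|^2=r^2$.*
2. *The matrix $\partial_s\varphi(0,0,0)$ is invertible.*
3. *Each $\Phi_s^*Z_i$ is a combination of the $Z_j$ with holomorphic coefficients. Moreover*
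$$(\mathcal Jf)\circ\Phi_s=\mathsf M_s\,\mathcal J(f\circ\Phi_s)$$
*for a matrix $\mathsf M_s(t,y)$, holomorphic in all variables, with $\mathsf M_0=I$.*

*Proof.* Let $\chi$ be the polynomial $(r^2-t^2-|y|^2)^K$. In the flat case put $V_j=\chi\partial_{y_j}$. In the contact case, associate with a function $h$ the field
$$V_h=hT+\sum_{j=1}^n\big((X_{n+j}h)X_j-(X_jh)X_{n+j}\big).$$
The $T$-component of $[X_i,V_h]$ is zero. Hence the flow of $V_h$ preserves $\operatorname{span}(X_1,\dots,X_m)$. Let $V_1,\dots,V_d$ correspond to $h=\chi,\ \chi p_j,\ \chi q_j$. At the origin they equal $\chi(0)$ times $T,\ -X_{n+j},\ X_j$.

Let $\Phi_s$ be the time-one map of $\sum s_jV_j$. The $V_j$ have no $\partial_t$ component and are polynomial in $(t^2,y)$. They vanish to order $K-1$ on the sphere and span $\mathbb R^d$ at the origin. Analytic dependence for ordinary differential equations and Gronwall's inequality give the form of $\Phi_s$ and properties 1 and 2.

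We have $\Phi_s^*X_i\in\operatorname{span}(X_j)$, and $\Phi_s^*(tT)$ is a combination of the $tX_j$ and $tT$. Because $\varphi$ depends on $t$ only through $t^2$,
$$\Phi_s^*\partial_t=\partial_t+tE_s,\qquad\Phi_s^*B=B+E_s,$$
where $E_s$ is a holomorphic combination of the $\partial_{y_j}$. Now $tE_s$ is a combination of the $Z_j$, and $E_s$ is a combination of the $X_j$ and their brackets. This proves 3. ∎

Property 2 has the following consequence.

**(∗)** *If $s\mapsto f(\Phi_s(t,0))$ extends holomorphically to a fixed polydisc, boundedly for small $t>0$, then $f$ is tangentially analytic.*

Indeed, one can solve $y=\varphi(s,t^2,0)$ for $s$ as a holomorphic function of $(t,y)$.

### 3.2. The implicit function argument

**Proposition 3.** *If $u$ is a smooth admissible solution of (1.2) with model $N$, then $\mathcal Ju$ is tangentially analytic.*

*Proof.* Fix $k\ge4(d+1)$ for which Proposition 1 holds. Let $W^l$ be the Hilbert completion of $C^\infty(O_r)$ for the norm $\|v\|_l^2=\sum_{|I|\le l}\|Z^Iv\|^2$.

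Since $T$ is a bracket, $W^{2l}\subset H^l$. In Leibniz's formula for $Z^I(vw)$ with $|I|\le k$, one factor carries at most $k/2$ derivatives and so lies in $H^{d+1}\subset C(O_r)$. Thus $W^k$ is a Banach algebra contained in $C(O_r)$.

Let $\mathcal X\subset W^{k+2}$ be the closure of the admissible $C^{k+2}$ functions on the half-space that are supported in $O_r$. For $v\in\mathcal X$, with constants independent of $r\le1$,
$$\|Bv\|_l\le C\|v\|_{l+2}\quad(l\le k),\qquad\|v\|_{k+1}\le Cr\|v\|_{k+2}.\tag{3.1}$$

The second bound is Poincaré's inequality for $X_1=\partial_{y_1}$. For the first, use $[\partial_t,tT]=[X_1,X_{n+1}]$ to write each $Z^I$ as a combination of products $X^{I'}\partial_t^a(tT)^b$ of the same length. If $b=0$, apply (2.1) to $X^{I'}v$. If $b\ge1$, use $tTBv=[X_1,X_{n+1}]\partial_tv$.

Let $L$ be the linearization of (1.2) at $u$. Its coefficients with respect to $\mathcal J$ are smooth, so (3.1) gives
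$$\|(L-N)v\|_k\le Cr\|v\|_{k+2}+C\|v\|_{k+1}\le C'r\|v\|_{k+2}.$$
By Proposition 1, we can fix $r$ so small that $L:\mathcal X\to W^k$ is bounded below. These are Hilbert spaces, so $L$ has a bounded left inverse $\mathcal R$.

Apply Lemma 2 with $K=k+4$, and set
$$\mathcal G(s,v)=\mathcal F\big(\Phi_s,\ \mathsf M_s\mathcal J(u+v)\big).$$
This is holomorphic from a neighbourhood of $0$ in $\mathbb C^d\times\mathcal X$ to $W^k$. To see this, expand $\mathcal F$ about $(t,y,\mathcal Ju(t,y))$. By Cauchy's estimates, the Taylor coefficient of multi-index $\beta$ has $C^k(O_r)$ norm at most $C^{|\beta|+1}$. So the series converges in the algebra $W^k$.

We have $\mathcal G(0,0)=0$ and $\partial_v\mathcal G(0,0)=L$. By the implicit function theorem, the small solutions of $\mathcal R\mathcal G(s,v)=0$ form the graph of a holomorphic map $s\mapsto v(s)$.

For small real $s$, put $v_s=u\circ\Phi_s-u$. It is smooth on $O_r$, and it is admissible because $\varphi$ is even in $t$. Its extension by zero is $C^{k+2}$ by property 1, so $v_s\in\mathcal X$. Also $v_s\to0$ as $s\to0$, and $\mathcal G(s,v_s)=0$ by property 3. Hence $v_s=v(s)$.

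It follows that $(\mathcal Ju)\circ\Phi_s=\mathsf M_s\mathcal J(u+v(s))$ extends holomorphically in $s$ with values in $C(O_r)$. Apply (∗). ∎

## 4. The normal direction

Put $D=t\partial_t$ and
$$\Lambda v=\big((t\partial_y)^\alpha D^jv\big)_{j\le1,\ j+|\alpha|\le2}.$$
In this section, the norm of a vector is the maximum of the norms of its components.

**Proposition 4.** *Let $v$ be vector-valued and smooth for $t>0$ near the origin. Suppose $D^2v=G(t,y,\Lambda v)$, with $G$ holomorphic near $0$. Assume that $v$, $Dv$ and $D^2v$ are tangentially analytic, and that*
$$v\sim\sum_{j\ge1}\ \sum_{0\le l\le j}v_{jl}(y)\,t^j(\log t)^l,$$
*where the coefficients are smooth and the expansion may be differentiated termwise. Then, near the origin, this expansion is a convergent power series in $(t,\,t\log t,\,y)$ with sum $v$.*

*Proof.* We need the following interpolation fact.

**(†)** *Let $f_t$ be holomorphic and $O(t^{-A})$ on a polydisc about $0$, and $O(t^b)$ at its real points. For each $b'<b$, $f_t=O(t^{b'})$ on a smaller polydisc.*

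This is the two-constants theorem on half-discs in the complex lines $\zeta\mapsto\operatorname{Re}y+\zeta\operatorname{Im}y/|\operatorname{Im}y|$. The harmonic measure of the diameter tends to $1$ as one approaches its midpoint.

*Step 1: each $v_{jl}$ is analytic at $0$.* Use induction on $j$. Subtract the terms of order less than $j$ and divide by $t^j$. The result is holomorphic in $y$ and $O(t^{-j})$ on a polydisc. At real points it equals $\sum_lv_{jl}(\log t)^l+O(t^{1/2})$.

Apply Lagrange interpolation in $\log t$ to its values at $t,t/e,\dots,t/e^j$. This gives $v_{jl}=g_t+O(t^{1/3})$ at real points, with $g_t$ holomorphic and $O(t^{-j-1})$. By (†), $g_t-g_{t/2}=O(t^{1/4})$ on a smaller polydisc. Thus $v_{jl}=\lim_ig_{2^{-i}}$ is analytic.

*Step 2: the series converges.* Taylor expansion in $y$ gives a formal solution $\hat v$. For series $f=\sum_{l\le j}f_{jl\alpha}t^j(\log t)^ly^\alpha$ and $0<\varepsilon\le1$, define
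$$[f]=\sum_{j+|\alpha|\le L}\ \sum_{l\le j}|f_{jl\alpha}|\;2^l\,\varepsilon^j\rho^{\,j+|\alpha|}\binom{j+|\alpha|}{j}^{-1}.$$
This seminorm is submultiplicative, because $\binom{j+a}{j}\binom{j'+a'}{j'}\le\binom{j+j'+a+a'}{j+j'}$.

On terms of order $j\ge1$ in $t$, the operator $D$ acts as $j+\partial_{\log t}$, and $\partial_{\log t}$ has norm at most $j/2$. So $D^{-1}$ has norm at most $2/j$ on these terms. On the same terms, $t\partial_{y_i}$ has norm at most $(j+1)\varepsilon$.

Put $U=D^2\hat v$ and $h=(t,y,\Lambda\hat v)$, so that $U=G(h)$. Letting $t\to0$ in the equation shows that $G(0)=0$. Hence there are $\delta>0$ and $C_0\ge1$, depending only on $G$, such that
$$[h]\le\delta\quad\Longrightarrow\quad[U]\le C_0[h].$$

Fix $\varepsilon=1/(48C_0)$ and an integer $j_0\ge4C_0$. Each component of $\Lambda\hat v$ equals $(t\partial_y)^\alpha D^{-i}U$ with $\max(1,|\alpha|)\le i\le2$.

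* If $\alpha\ne0$, its seminorm is at most $24\varepsilon[U]$.
* If $\alpha=0$, its terms with $j>j_0$ contribute at most $(2/j_0)[U]$. By Step 1, its terms with $j\le j_0$ contribute at most $\delta/4$ whenever $\rho\le\rho_0$, for some $\rho_0\le\delta/4$ independent of $L$.

Therefore, for $\rho\le\rho_0$, the inequality $[h]\le\delta$ implies $[h]\le\delta/4+[h]/2$, that is, $[h]\le\delta/2$. For fixed $L$, $[h]$ is continuous in $\rho$ and tends to $0$ with $\rho$. So $[h]\le\delta/2$ at $\rho=\rho_0$ for every $L$. This gives
$$|\hat v_{jl\alpha}|\le C^{j+|\alpha|}.\tag{4.1}$$
Thus $\hat v$ converges as a power series in $(t,t\log t,y)$. Its sum $\tilde v$ solves the equation.

*Step 3: $v=\tilde v$.* Let $C_1\geq 1$ be a Lipschitz constant for $G$ near $0$, and fix an integer $\mu>2C_1$. Put $W=v-\tilde v$.

By Step 1, the terms of order at most $\mu$ in the two expansions agree near $y=0$. By (†), $W$, $DW$ and $D^2W$ are $O(t^\mu)$ on a polydisc. On a smaller polydisc $|y|<\rho$, both $\Lambda v$ and $\Lambda\tilde v$ tend to $0$ with $t$. For small $t$ the equation therefore persists there, and
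$$|D^2W|\le C_1|\Lambda W|.$$

For large $R$ put $\omega(t,y)=\rho-|y|-Rt$. For functions holomorphic in $y$ on $\{t>0,\ \omega>0\}$, let $|f|_*=\sup(\omega/t)^\mu|f|$. Then $|D^2W|_*<\infty$.

The operator $D^{-1}f=\int_0^tf(\tau,y)\,d\tau/\tau$ has norm at most $1/\mu$. Cauchy's estimate on discs of radius $\omega/2$ gives
$$|t\partial_{y_i}D^{-1}f|\le2^{\mu+1}|f|_*\,t^\mu\int_0^t\omega(\tau,y)^{-\mu-1}d\tau\le\frac{2^{\mu+1}}{\mu R}\Big(\frac t\omega\Big)^\mu|f|_*.$$
Also
$$t^2\partial_{y_i}\partial_{y_j}D^{-2}=(t\partial_{y_i}D^{-1})(t\partial_{y_j}D^{-1})(1+D^{-1}).$$
For large $R$ we obtain $|\Lambda W|_*\le\mu^{-1}|D^2W|_*$. Hence $|D^2W|_*\le\frac12|D^2W|_*$, so $W=0$. ∎

## 5. Proof of Theorem D

**1 ⇒ 2.** By Proposition 3 and Montel's theorem, $u_0=u(0,\cdot)$ and $u_2=\frac12u_{tt}(0,\cdot)$ are analytic. Write $u=u_0+t^2(u_2+v)$. Then $v$ is smooth and vanishes at $t=0$, and
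$$u_2+v=\int_0^1(1-\vartheta)u_{tt}(\vartheta t,y)\,d\vartheta,$$
$$Bu=(D+2)(u_2+v),\qquad u_{tt}=(D+1)(D+2)(u_2+v).$$
So $v$, $Dv$ and $D^2v$ are tangentially analytic.

Every entry of $\mathcal Ju$ other than $u_{tt}$ is an analytic function of $(t,y,\Lambda v)$. Since $A_{00}$ is invertible, (1.2) can be solved in the form $D^2v=G(t,y,\Lambda v)$. Proposition 4 applies to the Taylor expansion of $v$, which has no logarithms. Hence $u$ is analytic.

**2 ⇒ 3** is immediate. For **3 ⇒ 1** we use a lemma.

**Lemma 5.** *Let $N$ be elliptic. Let $w\not\equiv0$ be smooth on the closed half-space, with all derivatives bounded, and suppose $Nw=0$ for $t>0$. Suppose that either*
$$w=e^{i\sum_{j\le m}\eta_jy_j}\phi(t)\ \text{ with }\eta\ne0,\qquad\text{or}\qquad w=e^{\pm iz}\phi(t,p).$$
*Then $Nu=0$ has a solution in $t>0$ that is smooth up to $t=0$ and not analytic at the origin. It is admissible if $w$ is.*

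*Proof.* By ellipticity $w$ is analytic in $t>0$, so it does not vanish identically near the origin. If all its derivatives vanish there, take $u=w$.

Otherwise choose $\alpha$ with $\partial^\alpha w(0)\ne0$. Let $\delta_j$ multiply $t,y_1,\dots,y_m$ by $j$ and, in the contact case, $z$ by $j^2$. Since $N$ is homogeneous, $u=\sum_{j\ge1}e^{-\sqrt j}\,w\circ\delta_j$ is a smooth solution.

There is a constant real vector field $E$, homogeneous under these dilations, with $Ew=iw$. All terms in the series for $E^l\partial^\alpha u(0)$ have the same argument. Keeping only $j=l^2$ gives
$$|E^l\partial^\alpha u(0)|\ge e^{-l}l^{2l}|\partial^\alpha w(0)|.$$
So $u$ is not analytic. ∎

If condition 1 fails, a kernel element $\phi$ of $N_\eta$ or $N_\pm$ gives such a $w$. This completes the proof of Theorem D. ∎

## 6. Proof of Theorem A

### 6.1. Two ordinary differential equations

**Lemma 6.** *Let $c,E\in\mathbb C$ and $\kappa\in\mathbb C\setminus(-\infty,0]$.*

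1. *The equation $\phi''+cB\phi=\kappa\phi$ has no nonzero even solution in $H^\infty(\mathbb R_+)$.*
2. *The equation $\phi''+cB\phi-t^2\phi=E\phi$ has a nonzero even Schwartz solution if and only if $c+1+E\in-4\mathbb N_0$.*
3. *If $c\notin-2\mathbb N_0$, every solution of either equation that is smooth up to $t=0$ is even.*

*Proof.* For 1, extend $\phi$ evenly, multiply the equation by $t$, and take the Fourier transform. This gives $((\xi^2+\kappa)\hat\phi)'=c\,\xi\hat\phi$. So $\hat\phi$ is a multiple of $(\xi^2+\kappa)^{c/2-1}$, and $\phi\in H^\infty$ forces the multiple to be zero.

For 2, write $\phi=e^{-t^2/2}\psi(t^2)$, with $\psi$ smooth on $[0,\infty)$. The equation becomes Kummer's equation
$$x\psi''+(\beta-x)\psi'-\alpha\psi=0,\qquad\alpha=\frac{c+1+E}4,\quad\beta=\frac{c+1}2.$$
The derivative $\psi^{(l)}$ solves it with parameters $\alpha+l$ and $\beta+l$. For large $l$, the solutions bounded at $0$ are multiples of ${}_1F_1(\alpha+l;\beta+l;x)$. This function is asymptotic to a nonzero multiple of $e^xx^{\alpha-\beta}$ as $x\to\infty$.

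If $\phi$ is Schwartz, then $\psi^{(l)}=O(e^{x/2})$, so $\psi^{(l)}=0$. Thus $\psi$ is a polynomial, and its leading coefficient gives $\alpha=-\deg\psi$. Conversely, if $\alpha=-j$ with $j\in\mathbb N_0$, Kummer's operator maps polynomials of degree at most $j$ to polynomials of degree less than $j$. It therefore has a polynomial kernel.

For 3, if $t^j$ is the lowest odd power in the Taylor series of $\phi$, the equation gives $j(j-1+c)=0$. ∎

### 6.2. The conjugated Laplacian

In the ACH case choose analytic Darboux coordinates centred at $o$, with $\theta=dz-p\cdot dq$. In both cases the dual metric is $t^2\sum g^{ij}Z_i\otimes Z_j$, where the $g^{ij}$ are analytic and $g^{0j}=\delta_{0j}+O(t)$. The volume density is $t^{-d_*-1}\varpi\,dt\,dy$, with $\varpi$ analytic and positive.

The $Z_i$ are divergence-free for Lebesgue measure, and $d_*^2/4+\lambda^2=\sigma(d_*-\sigma)$. So the operator
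$$P(\lambda)=t^{-\sigma-2}\big(\Delta_g+d_*^2/4+\lambda^2\big)t^\sigma$$
equals
$$\varpi^{-1}\sum_{i,j}\Big(Z_i+\delta_{i0}\frac{\sigma+1-d_*}t\Big)\varpi g^{ij}\Big(Z_j+\delta_{j0}\frac\sigma t\Big)+\frac{\sigma(d_*-\sigma)}{t^2}.$$
The terms in $t^{-2}$ cancel. With $c=2\sigma+1-d_*=1-2i\lambda$, we get
$$P(\lambda)=\sum g^{ij}Z_iZ_j+cB+\frac{\beta(y)}t+\sum b_iZ_i+b,$$
where $\beta,b_i,b$ are analytic and depend polynomially on $\lambda$. The equation in Theorem A is $P(\lambda)F=f/t$. Note that $\lambda\in\mathcal E_1$ exactly when $c\in-2\mathbb N_0$.

Suppose $\lambda\notin\mathcal E_1$, so that $c\ne0$. Define $u$ by
$$F=e^{-t\beta(y)/c}\big(u+tf(0,y)/c\big).$$
The exponential removes $\beta/t$, and the added term removes $f(0,y)/t$. Thus
$$\Big(\sum g^{ij}Z_iZ_j+cB+\sum b_i'Z_i+b'\Big)u=f',\tag{6.1}$$
with $b_i',b',f'$ analytic. Multiplying by $t$ and setting $t=0$ shows that $u$ is admissible in the Neumann sense.

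If instead $g$ and $F$ are even, then $P(\lambda)1$ is even, so $\beta=0$. Then $P(\lambda)F$ is smooth, so $f/t$ is analytic. In this case $u=F$ is an even solution of (6.1), whatever the value of $c$.

### 6.3. Checking the criterion

The model of (6.1) is
$$N=\partial_t^2+cB+\sum\gamma^{ij}(o)X_iX_j,$$
with the additional term $t^2T^2$ in the ACH case. It is elliptic. Parts 1 and 3 of Lemma 6 show that $N_\eta$ has no admissible kernel.

In the ACH case, $2\gamma$ is compatible with $d\theta$. A linear symplectic change of the $X_i$ therefore makes $\gamma^{ij}(o)=2\delta_{ij}$. Hence
$$N_\pm=\partial_t^2+cB-t^2-H_\pm,$$
where $H_\pm$ is metaplectically equivalent to $2(-\Delta_p+|p|^2)$. It has a basis of Schwartz eigenfunctions, with eigenvalues $E=2n+4l$, $l\in\mathbb N_0$.

For these eigenvalues, $c+1+E=2\sigma+4l$. Project onto the eigenfunctions and apply parts 2 and 3 of Lemma 6. An admissible kernel exists exactly when $\sigma\in-2\mathbb N_0$, that is, when $\lambda\in\mathcal E_2$. Theorem D now gives both analyticity statements.

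### 6.4. Sharpness and the Corollary

On real or complex hyperbolic space, take $g_1=0$ and constant $\gamma^{ij}$. Then $P(\lambda)=N$.

If $\lambda\in\mathcal E_2$, the even kernel just found and Lemma 5 give an even non-analytic solution. If $\lambda\in\mathcal E_1$, write $c=-2j$. The function $\phi=t^{j+1/2}K_{j+1/2}(t)$ is $e^{-t}$ times a polynomial, and it solves $\phi''+cB\phi=\phi$. Apply Lemma 5 with $\sum\gamma^{ij}\eta_i\eta_j=1$. This proves Theorem A. ∎

For the Corollary, put $F(\zeta)=t^{-\sigma(\zeta)}R(\zeta)h$. Then $tP(\zeta)F(\zeta)=0$ near $o$. The operator $tP(\zeta)$ has analytic coefficients and is polynomial in $\zeta$. So $tP(\lambda)$ applied to a Laurent coefficient of $F$ at $\lambda$ is a sum of analytic differential operators applied to earlier coefficients. By Theorem A and induction, all the coefficients are analytic. Expanding $t^{\sigma(\zeta)}$ at $\lambda$ finishes the proof. ∎

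## 7. Proof of Theorem B

Replace $x$ by $-x$ if necessary, and multiply the equation by a constant. We may then assume that the coefficient of $xu_{xx}$ at the origin is $1$, and that the tangential principal form satisfies $Q_0(\eta)\notin(-\infty,0]$ for $\eta\ne0$. In case (b), $Q_0$ is then positive definite.

**The side $x\ge0$.** The function $w(t,y)=u(t^2/4,y)$ is even, and
$$u_x=2Bw,\qquad xu_{xx}=w_{tt}-Bw,\qquad x\nabla_yu_x=\tfrac t2\nabla_yw_t.$$
So $w$ solves a flat system (1.2) with the elliptic model $\partial_t^2+\Gamma B+Q_0(\partial_y)$.

Put $\Gamma$ in triangular form and apply part 1 of Lemma 6 to one component after another. This verifies condition 1 of Theorem D in the even class. Hence $w$ is analytic. As it is even, $u$ agrees for $x\ge0$ with a function $\tilde u$ that is analytic near the origin.

By analytic continuation, $\tilde u$ solves the equation on both sides. The difference $U=u-\tilde u$ vanishes to infinite order on $x=0$.

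**The side $x<0$, case (a).** Here $PU=0$. The Fuchsian Holmgren theorem of Baouendi–Goulaouic ([BG1, Theorem 2], also stated in [Zu]) says that, for any operator (1.1) with analytic coefficients, a smooth solution of $PU=0$ vanishing to infinite order on $x=0$ vanishes near the origin. It needs no ellipticity or reality assumption. So $U=0$.

**The side $x<0$, case (b).** Subtract the two equations and put $W(t,y)=U(-t^2/4,y)$. The mean value formula gives
$$W_{tt}+\sum b_jW_{ty_j}-\sum a_{ij}W_{y_iy_j}=O\big(t^{-1}|W_t|+|\nabla_yW|+|W|\big).$$
The coefficients are smooth real scalars, and $(a_{ij})$ is symmetric and positive definite. For small $r$ and large $R$, set
$$e(t)=\int_{|y|<r-Rt}\Big(|W_t|^2+\sum a_{ij}W_{y_i}\cdot W_{y_j}+|W|^2\Big)dy.$$
Differentiate and integrate by parts. For large $R$ the boundary term is nonpositive, so $e'\le Ce/t$. Thus $t^{-C}e(t)$ is nonincreasing. It tends to $0$ as $t\to0$, because $W$ vanishes to infinite order. Hence $W=0$. ∎

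## 8. Proof of Theorem C

Let $g_{j\bar k}=(-\log\varrho)_{j\bar k}$ and $u=w+\log\varrho$. The equation becomes
$$\mathcal M(u):=\log\frac{\det(g_{j\bar k}+u_{j\bar k})}{\det g_{j\bar k}}-(n+2)u+\log\big(\varrho^{n+2}\det g_{j\bar k}\big)=0.$$
The last term is smooth on $\overline\Omega$ and analytic at $o$. We use two classical results.

* **Cheng–Yau [CY].** The metric $g$ is complete with bounded geometry. The function $u$ lies in all the associated Hölder spaces $C_g^{k,\alpha}$, and $g_{j\bar k}+u_{j\bar k}$ is uniformly equivalent to $g$. By the maximum principle and Schauder estimates, $\mathcal M'(u):C_g^{2,\alpha}\to C_g^{0,\alpha}$ is an isomorphism.
* **Lee–Melrose [LM].** There is an expansion $u\sim\sum_{l\ge0}a_l(\varrho^{n+2}\log\varrho)^l$ with $a_l\in C^\infty(\overline\Omega)$. It may be differentiated termwise.

**Coordinates.** Near $o$, choose an analytic field $\mathbf n$ with $d\varrho(\mathbf n)=1$ and $d^c\varrho(\mathbf n)=0$. Take analytic Darboux coordinates $y$ for $d^c\varrho|_{\partial\Omega}$, centred at $o$, and extend them constantly along $\mathbf n$. Put $t=\sqrt\varrho$.

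Let $\mathsf J$ be the complex structure, and let $Y_1,\dots,Y_{2n}$ be an analytic frame of $\ker d\varrho\cap\ker d^c\varrho$. We have $d^c\varrho=dz-p\cdot dq+O(t^2)\,dy$. So, over the analytic functions of $(t,y)$, the fields $tZ_i$ generate the same module as
$$\varrho\,\mathbf n,\qquad\varrho\,\mathsf J\mathbf n,\qquad tY_1,\dots,tY_{2n}.$$
This module is closed under brackets and under $\mathsf J$.

Consequently, in the frame $tZ_i$, the components of $dd^cu$ are analytic linear combinations of the entries of
$$\widehat{\mathcal J}u=\big(u,\ (tZ_iu),\ (tZ_i(tZ_ju))\big).$$
In the same frame $g$ is analytic, and it is positive definite at $t=0$ by strict pseudoconvexity. By the Lee–Melrose expansion, $\widehat{\mathcal J}u$ tends to $(u(o),0,0)$ at $o$. Near $o$ we may therefore write
$$\mathcal M(u)=\mathcal F(t,y,\widehat{\mathcal J}u),$$
with $\mathcal F$ holomorphic near the limiting value. Its derivative there in the argument $D^2u$ is a positive multiple of $|dt/t|_g^2$, and so is nonzero.

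**Tangential analyticity.** Take the contact flows of Lemma 2, with $r$ small and $K=6$. They preserve $t$, so property 3 gives
$$(\widehat{\mathcal J}f)\circ\Phi_s=\widehat{\mathsf M}_s\,\widehat{\mathcal J}(f\circ\Phi_s),$$
with $\widehat{\mathsf M}_s$ holomorphic. Extend $\Phi_s$ and $\widehat{\mathsf M}_s$ by the identity outside $O_r$. By property 1 they are then holomorphic in $s$ with values in $C^3$ and $C^1$ respectively, in the coordinates $(t,y)$.

Define $\mathcal G(s,v)=\mathcal F\big(\Phi_s,\widehat{\mathsf M}_s\widehat{\mathcal J}(u+v)\big)$ on $O_{2r}$, and $\mathcal G(s,v)=\mathcal M(u+v)$ outside $O_r$. The definitions agree on the overlap. Since $C_g^{0,\alpha}$ is a Banach algebra, $\mathcal G$ is holomorphic from a neighbourhood of $0$ in $\mathbb C^d\times C_g^{2,\alpha}$ to $C_g^{0,\alpha}$. Its derivative $\partial_v\mathcal G(0,0)=\mathcal M'(u)$ is invertible.

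For small real $s$, the function $v_s=u\circ\Phi_s-u$ solves $\mathcal G(s,v_s)=0$. All derivatives of $u$ along the fields $tZ_i$ are continuous up to $t=0$, so $v_s\to0$ in $C_g^3$. By the implicit function theorem, $v_s$ extends holomorphically in $s$ with values in $C_g^{2,\alpha}$. By (∗), $\widehat{\mathcal J}u$ is tangentially analytic.

**Convergence.** In particular $u_0=u|_{t=0}$ is analytic. Put $v=u-u_0$. The entries of $\widehat{\mathcal J}u$ other than $D^2u=D^2v$ are analytic functions of $(t,y,\Lambda v)$. So the equation can be solved for $D^2v$, and Proposition 4 applies to the Lee–Melrose expansion of $v$.

That expansion contains only terms $t^j(\log t)^l$ with $j$ even and $j\ge(2n+4)l$. Each is a constant multiple of
$$\varrho^{\,j/2-(n+2)l}\,(\varrho^{n+2}\log\varrho)^l.$$
By (4.1), $u$ is a convergent power series in $(\varrho,\,y,\,\varrho^{n+2}\log\varrho)$. Since $(\varrho,y)$ are analytic coordinates at $o$, Theorem C follows. ∎

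## References

* [An] S. Angenent, *Nonlinear analytic semiflows*, Proc. Roy. Soc. Edinburgh A 115 (1990).
* [BG1] M. S. Baouendi, C. Goulaouic, *Cauchy problems with characteristic initial hypersurface*, Comm. Pure Appl. Math. 26 (1973).
* [BG2] M. S. Baouendi, C. Goulaouic, *Nonanalytic-hypoellipticity for some degenerate elliptic operators*, Bull. Amer. Math. Soc. 78 (1972).
* [BCH] P. Bolley, J. Camus, B. Hanouzet, *Étude de l'analyticité et de la régularité Gevrey pour une classe de problèmes aux limites elliptiques et dégénérés*, Astérisque 19 (1974).
* [CY] S.-Y. Cheng, S.-T. Yau, *On the existence of a complete Kähler metric on non-compact complex manifolds and the regularity of Fefferman's equation*, Comm. Pure Appl. Math. 33 (1980).
* [Cu] T. Cunningham, *Microlocal analysis and spectral gap for complex hyperbolic manifolds*, arXiv:2609.28853.
* [EMM] C. Epstein, R. Melrose, G. Mendoza, *Resolvent of the Laplacian on strictly pseudoconvex domains*, Acta Math. 167 (1991).
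* [FK] M. Fotouhi, H. Koch, *Higher regularity of the free boundary in a semilinear system*, arXiv:2212.13321.
* [GZ] J. Galkowski, M. Zworski, *Analytic hypoellipticity of Keldysh operators*, arXiv:2003.08106.
* [Gu] C. Guillarmou, *Meromorphic properties of the resolvent on asymptotically hyperbolic manifolds*, Duke Math. J. 129 (2005).
* [GS] C. Guillarmou, A. Sá Barreto, *Scattering and inverse scattering on ACH manifolds*, arXiv:math/0605538.
* [HJ1] Q. Han, X. Jiang, *The convergence of boundary expansions and the analyticity of minimal surfaces in the hyperbolic space*, arXiv:1801.08348.
* [HJ2] Q. Han, X. Jiang, *Asymptotics and convergence for the complex Monge–Ampère equation*, arXiv:1806.05371.
* [HL] G. Huang, Y. Lü, *Analyticity of the solutions to degenerate Monge–Ampère equations*, arXiv:2012.02656.
* [KL] S. Kichenassamy, W. Littman, *Blow-up surfaces for nonlinear wave equations I, II*, Comm. Partial Differential Equations 18 (1993).
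* [KRS] H. Koch, A. Rüland, W. Shi, *The variable coefficient thin obstacle problem: higher regularity*, arXiv:1605.02002.
* [LM] J. Lee, R. Melrose, *Boundary behaviour of the complex Monge–Ampère equation*, Acta Math. 148 (1982).
* [MM] R. Mazzeo, R. Melrose, *Meromorphic extension of the resolvent on complete spaces with asymptotically constant negative curvature*, J. Funct. Anal. 75 (1987).
* [Ta] D. Tartakoff, *The local real analyticity of solutions to $\Box_b$ and the $\bar\partial$-Neumann problem*, Acta Math. 145 (1980).
* [Tr] F. Treves, *Analytic hypo-ellipticity of a class of pseudodifferential operators with double characteristics and applications to the $\bar\partial$-Neumann problem*, Comm. Partial Differential Equations 3 (1978).
* [Zu] C. Zuily, *Real analyticity of radiation patterns of resonant states on asymptotically hyperbolic manifolds*, arXiv:1611.10250.
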